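\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Ck}{\mathsf{C}_k}
\newcommand{\Wh}{\widehat{W}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\Nb}{\overline{\mathcal{N}}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\vir}{\mathrm{vir}}
\DeclareMathOperator{\ev}{ev}

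\begin{document}

\title[CCS-numbers and rational curves in fillings]{Cheeger-Chern-Simons numbers of lens spaces and rational curves in the symplectic fillings of Veronese cone singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L=\mathbb{S}^{2n-1}/\Ck$, with $n\geq3$ and $k\geq2$, be the link of the cone over the $k$-th Veronese embedding of $\CP^{n-1}$. In Theorem~\ref{th:main} we prove that $L$ has a strong symplectic filling without rational curves if and only if $k\geq 2n-2$. Hence, for $k\leq 2n-3$ it has no Liouville filling and no symplectically aspherical filling. This settles the Liouville fillability problem for the non-terminal cones with $n\leq k\leq 2n-3$, the first of which has link $\mathbb{S}^5/\mathsf{C}_3$; for $k>n$ these cones are not even canonical. For every $k$ we also prove that a filling with torsion first Chern class contains rational curves. The proofs compare the top Cheeger-Chern-Simons number of the natural representation of $\Ck$, computed with a resolution and with a filling, and use an identity between twisted Gromov-Witten invariants of a compactification of the filling.
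\end{abstract}
\maketitle

\section{Introduction}

The link of an isolated singularity has a natural contact structure. A resolution of the singularity gives a strong symplectic filling of the link, and a smoothing gives a Liouville filling. By a theorem of Schlessinger \cite{Sch}, isolated quotient singularities of dimension $n\geq3$ have no smoothings. The corresponding symplectic problem is to decide whether their links have Liouville fillings.

In this article we study the lens spaces $L=\mathbb{S}^{2n-1}/\Ck$, where the cyclic group $\Ck$ acts on $\CC^n$ by scalars. The singularity $\CC^n/\Ck$ is terminal if $k<n$, canonical but not terminal if $k=n$, and not canonical if $k>n$. For $k=2$, Eliashberg conjectured that $L$ has no Liouville filling (see \cite{EKP}). Zhou \cite{Z1} proved this when $n$ is not a power of $2$, and obtained similar results for odd primes $k$ and suitable large $n$. Ghiggini and Niederkr\"uger \cite{GN} gave another proof for $k=2$ and $n$ odd. In \cite{Z2} Zhou proved the whole conjecture and extended it to a long list of terminal quotient singularities. Terminality enters these results through the indices of the Reeb orbits, which make the relevant Floer theory independent of the filling. As far as we know, no link of a non-terminal quotient singularity had been shown not to be Liouville fillable.

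A Liouville filling contains no rational curves (Definition~\ref{def:nrc}). Our main result, Theorem~\ref{th:main}, determines which of these lens spaces have a filling with this weaker property:
\begin{center}
\emph{$L$ has a strong filling without rational curves if and only if $k\geq 2n-2$.}
\end{center}
Thus, the obstruction to Liouville fillings continues well past the terminal and the canonical singularities, up to $k=2n-3$. In Theorem~\ref{th:CY} we prove, for every $k\geq2$, that a filling without rational curves cannot have torsion first Chern class. We do not decide whether Liouville fillings exist when $k\geq2n-2$.

Our starting point is the article \cite{ACR} by Arciniega-Nev\'arez, Cisneros-Molina and Romano-Vel\'azquez. They study a surface singularity through the Cheeger-Chern-Simons numbers (CCS-numbers) of the representations of its local fundamental group, and they compute these numbers by extending the flat bundles over a resolution or over a smoothing. We use this comparison as an obstruction. The resolution shows that the top CCS-number of the natural representation of $\Ck$ is $\pm1/k$. Hence, any filling over which the flat line bundle of $L$ extends has a class $\alpha$ of degree two with $\int\alpha^n\neq0$. In Theorem~\ref{th:ext} we construct the extension over any filling with torsion first Chern class and without rational curves.

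Next, we compactify the filling by adding a divisor $D\cong\CP^{n-1}$. In Theorem~\ref{th:identity} we show that the absence of rational curves in the filling imposes a differential identity on the Gromov-Witten invariants twisted by $\cO(D)$. If the first Chern class is torsion, this identity contradicts $\int\alpha^n\neq0$. If it is not torsion and $k\leq2n-3$, the identity forces two consecutive coefficients of a polynomial with simple real roots to vanish, which is impossible.

Finally, we give applications to links of singularities and to projective spaces embedded as symplectic hypersurfaces.

\section{Fillings and CCS-numbers of lens spaces}

In this section we fix the notation and we compute the top CCS-number of the natural representation. For the theory of $J$-holomorphic curves we refer to \cite{MS}. Throughout, $n\geq3$ and $k\geq2$.

\subsection{Fillings and their compactification}

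Let $\Ck$ be the group of $k$-th roots of unity, let $\chi\colon\Ck\to\CC^*$ be the inclusion and let $\rho=\chi^{\oplus n}$ be the \emph{natural representation}. We give $L=\mathbb{S}^{2n-1}/\Ck$ its standard contact structure.

By a \emph{filling} we mean a strong filling, that is, a compact connected symplectic manifold $(W,\omega)$ with convex contact boundary $L$. The end of its completion $\Wh$ is identified with the end of $\CC^n/\Ck$.

\begin{definition}\label{def:nrc}
A filling $W$ is \emph{without rational curves} if $\Wh$ has a tame almost complex structure $J$, standard outside a compact set, such that every $J$-holomorphic sphere in $\Wh$ is constant.
\end{definition}

If $\omega$ vanishes on $\pi_2(W)$, in particular if $W$ is a Liouville filling, every such $J$ has this property.

Let $W$ be a filling without rational curves. After enlarging $W$ inside $\Wh$ and rescaling $\omega$, we may assume that
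\begin{equation*}
\Wh=W\cup\{|x|\geq1\}/\Ck
\end{equation*}
and that $J$ is standard near the second piece. Adding to $(\CC^n\setminus\{0\})/\Ck$ a divisor $D=\CP^{n-1}$ at infinity gives the total space of $\cO(k)$. We obtain a closed almost complex manifold
\begin{equation*}
X=\Wh\cup D .
\end{equation*}
By symplectic cutting, $\omega|_W$ extends to a symplectic form on $X$ which is K\"ahler outside $W$. From now on $\omega$ denotes this form.

We also write $D$ for the Poincar\'e dual class of the divisor, and we call $\langle D,A\rangle$ the \emph{degree} of $A\in H_2(X)$. The class $\ell$ of a line in $D$ has degree $k$. By positivity of intersections we have:
\begin{equation}\label{eq:positive}
\text{every non-constant $J$-holomorphic sphere in $X$ has positive degree.}
\end{equation}

\subsection{The cohomology of the compactification}\label{ssec:coh}

Let $\mathsf{H}=H^{\mathrm{even}}(X;\QQ)$. For $x\in H^{2j}$ we write $|x|=j$, and $\pt$ is the class of a point. Let $\iota\colon D\to X$ be the inclusion. Since $\iota^*D$ is $k$ times the hyperplane class, $\iota^*$ is surjective and $\iota_*$ is injective. The image of $\iota_*$ is the ideal
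\begin{equation*}
\mathsf{K}=\QQ D\oplus\dots\oplus\QQ D^n,\qquad D^n=k^{n-1}\pt .
\end{equation*}
Write $\mathsf{H}\cap\ker\iota^*=I\oplus\QQ\,\pt$, where $I$ is spanned by the classes with $|x|<n$. Then $D\cdot I=0$ and
\begin{equation}\label{eq:split}
\mathsf{H}=R\oplus\mathsf{K},\qquad R=\QQ\oplus I .
\end{equation}
We give $R$ the ring structure of $\mathsf{H}/\mathsf{K}$. By the Gysin sequence, $R\cong H^{\mathrm{even}}(W;\QQ)$. We denote by $\varepsilon\colon R\to\QQ$ the augmentation.

In particular, we regard each $\alpha\in H^2(W;\QQ)$ as an element of $I$. Its power $\alpha^n$ is zero in $R$, but the number $\int_X\alpha^n$ need not be zero.

Set $\kappa=c_1(X)-D$. It is an integral class and $\iota^*\kappa=c_1(D)$. Therefore
\begin{equation}\label{eq:kappa}
\kappa=\frac nk D+c,
\end{equation}
where $c\in I$ is the rational first Chern class of $W$. Note that $\kappa(\ell)=n$.

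\subsection{The top CCS-number of the natural representation}

Let $V_\chi$ and $V_\rho=V_\chi^{\oplus n}$ be the flat bundles over $L$ associated to $\chi$ and $\rho$. Cheeger and Simons \cite{CS} defined a class $\widehat{c}_{\rho,n}\in H^{2n-1}(L;\CC/\ZZ)$ with the following property. If $L$ bounds a compact oriented manifold over which $V_\rho$ extends as a bundle with connection, then $\widehat{c}_{\rho,n}([L])$ is the integral of the $n$-th Chern form, modulo $\ZZ$. As in \cite{ACR}, we call $\widehat{c}_{\rho,n}([L])$ a CCS-number of $\rho$.

\begin{proposition}\label{prop:ccs}
We have $\widehat{c}_{\rho,n}([L])=\pm\frac1k$. If $V_\chi$ extends to a complex line bundle over $W$, with rational Chern class $\alpha$, then
\begin{equation*}
\int_X\alpha^n\equiv\pm\frac1k\mod\ZZ .
\end{equation*}
\end{proposition}

\begin{proof}
Choose a connection on the extension which is the flat one near $L$. Its Chern form has compact support, and extended by zero it represents $\alpha\in I$. Applying the property above to the sum of $n$ copies of the extension, we get $\widehat{c}_{\rho,n}([L])\equiv\int_X\alpha^n$.

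We can do the same computation with the resolution $\cO(-k)\to\CC^n/\Ck$, with exceptional divisor $E$. The pull-back of one of the bundles $\cO(\pm1)$ extends $V_\chi$, and its Chern class with compact support is $\pm E/k$. Since $\int E^n=(-k)^{n-1}$, the CCS-number is $\pm1/k$.
\end{proof}

\section{Extension of the flat line bundle}\label{sec:ext}

In this section $W$ is a filling without rational curves such that $c=0$. We prove that $V_\chi$ extends over $W$ by pushing forward a line bundle from a moduli space of spheres. The use of such spaces to study a filling goes back to Gromov, Eliashberg, Floer and McDuff \cite{McD}; for real projective spaces see \cite{GN}.

\subsection{Planes}

Fix $p=[1:0:\dots:0]\in D$. A \emph{plane} is a $J$-holomorphic map $u\colon\CP^1\to X$ with $u^{-1}(D)=\{\infty\}$ and $u(\infty)=p$. Its degree $d$ is its order of contact with $D$. By \eqref{eq:kappa}, $\kappa(u)=nd/k$, and this is a positive integer. Every plane covers a simple plane. A \emph{marked plane} is a plane with the points $z_1=\infty$ and $z_2\in\CC$, up to reparametrization.

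Write $x=(x_1,x')\in\CC\times\CC^{n-1}$, let $e_1=(1,0)$ and set
\begin{equation*}
\Omega=\{|x'|>1\}/\Ck\subset\Wh .
\end{equation*}
The planes $z\mapsto[v+ze_1]$ contained in $\{|x|\geq1\}/\Ck\cup D$ will be called \emph{standard}. They are simple, and letting $v'$ go to infinity we see that their class is $\ell$.

\begin{lemma}\label{lem:standard}
A plane of degree $d\leq k$ which misses the interior of $W$, or which meets $\Omega$, is standard up to reparametrization.
\end{lemma}

\begin{proof}
The functions $x_1^{-k}$ and $x'/x_1$ are holomorphic coordinates centred at $p$. Thus, as $z\to\infty$, we have that $|x_1|$ grows like $|z|^{d/k}$ along $u$, and $|x'|=O(|z|^{d/k-1})$ is bounded.

If $u$ misses the interior of $W$, then $u|_\CC$ lifts to a holomorphic map to $\CC^n$. The growth estimates show that $d=k$, that $x_1$ is affine and that $x'$ is constant.

In general, extend $\max(\log|x'|,0)$ by zero over $W$. Its composition with $u$ is a bounded subharmonic function on $\CC$, so it is constant. Hence, if $u$ meets $\Omega$, then $u(\CC)\subset\Omega$ and we are in the first case.
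\end{proof}

For the rest of the section we replace $J$ by a small generic perturbation in the interior of $W$. Lemma~\ref{lem:standard} is not affected. By Gromov compactness, \eqref{eq:positive} still holds for spheres of area at most $\omega(\ell)$, and we only consider these.

\begin{lemma}\label{lem:dim}
The simple marked planes in a class $A$ of degree $d\leq k$ form an oriented manifold of real dimension $2\kappa(A)$.
\end{lemma}

\begin{proof}
Spheres with two marked points have expected complex dimension $n-1+c_1(A)$. The condition $u(z_1)=p$ has codimension $n$, and the contact of order $d$ adds $d-1$ conditions. This leaves $\kappa(A)$.

For generic $J$, simple spheres which meet the region of perturbation are regular, also with tangency conditions \cite[\S6]{CM}. The remaining planes are standard. For these, the infinitesimal deformations of the map are given by $\delta x_1=O(z)$ and $\delta x'=O(1)$. They are the sections of $\cO(1)\oplus\cO^{n-1}$, which has no $H^1$, so standard planes are regular too.
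\end{proof}

\begin{lemma}\label{lem:limit}
Let $(C,z_1,z_2,u)$ be a stable map with $u(z_2)\notin D$ which is a limit of marked planes of degree at most $k$ and area at most $\omega(\ell)$. Then either it is a marked plane, or it consists of planes attached at their points $\infty$ to a tree of constant components containing $z_1$, with $z_2$ on one of the planes.
\end{lemma}

\begin{proof}
A non-constant component inside $D$ has degree at least $k$. By \eqref{eq:positive} it would be the only non-constant component, and then $u(z_2)\in D$. So there is no such component.

It follows that each connected component of $u^{-1}(D)$ contributes positively to the intersection number with $D$. This contribution persists for nearby maps, so the component contains $z_1$. Thus $u^{-1}(D)$ is connected, and it is mapped to $p$.

By \eqref{eq:positive} each non-constant component meets $u^{-1}(D)$. Since $C$ has genus zero, it does so in only one point, and two such components cannot be joined away from $u^{-1}(D)$. A tree of constant components away from $u^{-1}(D)$ would therefore have one attaching point and at most one marked point, contradicting stability.
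\end{proof}

\subsection{The extension theorem}

\begin{theorem}\label{th:ext}
Let $W$ be a filling without rational curves such that $c_1(W)$ is torsion. Then $V_\chi$ extends to a complex line bundle over $W$.
\end{theorem}

\begin{proof}
Let $Z\subset\Wh$ be the set of points which lie on a plane with $\kappa\leq n-2$ and area at most $\omega(\ell)$. It is closed by Gromov compactness and Lemma~\ref{lem:limit}, and it is disjoint from $\Omega$ by Lemma~\ref{lem:standard}. By Lemma~\ref{lem:dim}, it is covered by countably many smooth images of manifolds of dimension at most $2n-4$. Hence its covering dimension is at most $2n-4$, and in Borel-Moore homology with integer coefficients we have
\begin{equation}\label{eq:BM}
H^{\mathrm{BM}}_{2n-2}(\Wh\setminus Z)\cong H^{\mathrm{BM}}_{2n-2}(\Wh)\cong H^2(W;\ZZ).
\end{equation}

Let $\mathcal{N}$ be the oriented $2n$-manifold of simple marked planes in the class $\ell$ with $u(z_2)\notin Z$. Let $\Nb$ be its closure among the stable maps with $u(z_2)\in\Wh\setminus Z$. Evaluation at $z_2$ is a proper map
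\begin{equation*}
\ev\colon\Nb\to\Wh\setminus Z .
\end{equation*}

Take an element of $\Nb$. By Lemma~\ref{lem:limit} and the definition of $Z$, the component which contains $z_2$ covers a simple plane with $\kappa\geq n-1$. The total value of $\kappa$ is $n<2(n-1)$, so this component is simple. Therefore, an element of the closed subset $\Nb\setminus\mathcal{N}$ consists of a simple marked plane with $\kappa=n-1$ and a simple plane with $\kappa=1$, joined by a constant component which carries $z_1$.

This has two consequences. First, by Lemma~\ref{lem:dim}, $\Nb\setminus\mathcal{N}$ has dimension at most $2n-2$, so the fundamental class of $\mathcal{N}$ extends to a class $[\Nb]\in H^{\mathrm{BM}}_{2n}(\Nb)$. Second, the elements of $\Nb$ have no automorphisms, so the cotangent lines at $z_1$ form a line bundle $\mathcal{L}$ over $\Nb$. Using \eqref{eq:BM}, define
\begin{equation*}
a=\ev_*\bigl(c_1(\mathcal{L})\cap[\Nb]\bigr)\in H^2(W;\ZZ).
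\end{equation*}

It remains to compute $a|_L$. By Lemma~\ref{lem:standard}, $\ev$ is a homeomorphism over $\Omega$: the point $[v]$ corresponds to the plane $z\mapsto[v+ze_1]$ with $z_2=0$. The coordinate $z$ trivializes $\mathcal{L}$ over the covering $\{|x'|>1\}$ of $\Omega$. Replacing $v$ by $\zeta v$, with $\zeta\in\Ck$, multiplies this coordinate by $\zeta$. Hence $\mathcal{L}|_\Omega$ is the flat bundle of $\chi^{\pm1}$.

The inclusion of $\Omega$ in the end of $\Wh$ is homotopy equivalent to $\mathbb{S}^{2n-3}/\Ck\subset L$, which induces an isomorphism in $H^2$ because $n\geq3$. Thus $a|_L=\pm c_1(V_\chi)$, and the theorem follows.
\end{proof}

By Proposition~\ref{prop:ccs} we get the following consequence.

\begin{corollary}\label{cor:alpha}
Under the hypotheses of Theorem~\ref{th:ext}, there is a class $\alpha\in H^2(W;\QQ)$ with $\int_X\alpha^n\neq0$.
\end{corollary}

\section{Twisted Gromov-Witten invariants of the compactification}

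In this section $W$ is any filling without rational curves, and $J$ is as in Definition~\ref{def:nrc}. We consider the Gromov-Witten invariants of $X$ twisted by $\cO(D)$, which were introduced to study hypersurfaces in mirror symmetry \cite{Giv,Pan,CG}. For their relation with the complement of the hypersurface in the algebraic setting, see \cite{IMM}. We give direct proofs of the properties that we use.

\subsection{Virtual fundamental classes}

Let $\Mb_m(A)$ be the space of stable $J$-holomorphic maps of genus zero in the class $A$, with marked points $z_1,\dots,z_m$ and evaluation maps $\ev_i$. It has a rational virtual class of real dimension $2(n-3+m+c_1(A))$, with the following standard properties (see \cite{FO,LT}, and \cite{HS,Hir} for a construction with global charts).
\begin{enumerate}[(V1)]
\item Over the open set of unobstructed maps, it is the fundamental class.
\item The virtual class of $\Mb_{m+1}(A)$ is the pull-back of that of $\Mb_m(A)$ under the forgetful map.
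\item Its restriction over a boundary point of the space of stable curves with four marked points is the sum, over $A=A_1+A_2$, of the products of the virtual classes of $\Mb_3(A_1)$ and $\Mb_3(A_2)$, intersected with the diagonal of $X$ at the node.
\end{enumerate}

From now on we take homology classes modulo torsion. Let $\Lambda$ be the Novikov ring of formal sums $\sum r_Aq^A$, $r_A\in\QQ$, with finitely many terms below each bound on $\omega(A)$. A class $a\in H^2(X;\QQ)$ defines the derivation $\partial_aq^A=\langle a,A\rangle q^A$. We write $\theta=\partial_D$.

\subsection{The twisted two-point operator}

Since $J$ is integrable near $D$, the line bundle $\cO(D)$ has $J$-holomorphic transition functions and a $J$-holomorphic section $s_D$ with zero set $D$. For a stable map $u\colon C\to X$, the holomorphic line bundle $u^*\cO(D)$ has non-negative degree on each component. Hence the spaces
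\begin{equation*}
E=H^0\bigl(C,u^*\cO(D)\bigr),\qquad E'=H^0\bigl(C,u^*\cO(D)(-z_1)\bigr)
\end{equation*}
form orbifold vector bundles over $\Mb_m(A)$. The rank of $E'$ is the degree of $A$, and their Euler classes satisfy $e(E)=\ev_1^*D\cdot e(E')$. Both bundles are unchanged if we forget a marked point other than $z_1$.

Define an operator $\cG=\sum_{A\neq0}q^A\cG_A$ on $\mathsf{H}\otimes\Lambda$ by
\begin{equation*}
\int_X\cG_A(x)\,y=\int_{[\Mb_2(A)]^{\vir}}e(E')\,\ev_1^*x\,\ev_2^*y .
\end{equation*}
By \eqref{eq:positive}, only classes of positive degree occur. Counting dimensions, we get
\begin{equation}\label{eq:degG}
|\cG_A(x)|=|x|+1-\kappa(A).
\end{equation}

Statements \ref{it:comm}--\ref{it:D} below are usual properties of the twisted theory (compare \cite{Pan,KKP}). Statement \ref{it:W} is the one which uses the absence of rational curves in $W$.

\begin{proposition}\label{prop:G}
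The operator $\cG$ has the following properties.
\begin{enumerate}[1.]
\item\label{it:comm} The operators $T_a=a+\partial_a\cG$, with $a\in H^2(X;\QQ)$, commute.
\item\label{it:unit} $\int_X\cG(x)=0$ for all $x$.
\item\label{it:D} $\cG(D^j)=0$ for $1\leq j<n$, and $\cG(\pt)=q^\ell D$.
\item\label{it:W} $\cG(x)\equiv\cG(1)\,x$ modulo $\mathsf{K}\otimes\Lambda$, for all $x$.
\end{enumerate}
\end{proposition}

\begin{proof}
\ref{it:comm}. By (V2), $\int_XT_a(x)y$ is the generating series of the integrals of $e(E')\ev_1^*x\,\ev_2^*y\,\ev_3^*a$ over the spaces $\Mb_3(A)$, including $A=0$. Suppose that $C=C_1\cup C_2$, with $z_1\in C_1$ and node $z_0$. We have the exact sequence
\begin{equation*}
0\to H^0\bigl(C_2,u^*\cO(D)(-z_0)\bigr)\to E'\to H^0\bigl(C_1,u^*\cO(D)(-z_1)\bigr)\to0 .
\end{equation*}
Integrate $e(E')\ev_1^*x\,\ev_2^*y\,\ev_3^*a\,\ev_4^*b$ over the boundary points $(13|24)$ and $(14|23)$. By (V3) and the exact sequence, we obtain $\int_XT_bT_a(x)y$ and $\int_XT_aT_b(x)y$. They agree because the two points are homologous.

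\ref{it:unit}. For $y=1$ the integrand is pulled back from $\Mb_1(A)$, so the integral vanishes by (V2).

\ref{it:D}. We have $e(E')\ev_1^*D^j=e(E)\ev_1^*D^{j-1}$. The section $u^*s_D$ of $E$ vanishes exactly on the stable maps into $D$. These are unobstructed as maps to $X$, because $TD$ and $\cO(k)$ are globally generated. The section is transverse along them, since $H^0(u^*TX)\to H^0(u^*\cO(k))$ is surjective. By (V1), the integral is a two-point invariant of $\CP^{n-1}$. For dimension reasons, the only non-zero invariant of this kind counts the line through two points.

\ref{it:W}. Let $U\subset\Mb_2(A)$ be the open set where $u(z_2)\notin D$ and $u(z_1)\neq u(z_2)$. For a map in $U$, the chain of components from $z_1$ to $z_2$ contains a non-constant component. By \eqref{eq:positive}, $u^*\cO(D)$ has positive degree on it. Thus, there is a section which vanishes at $z_1$ and not at $z_2$. In other words, $E'\to\ev_2^*\cO(D)$ is surjective over $U$. The target is trivialized by $s_D$, so $e(E')|_U=0$.

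Let $y\in\mathsf{H}$ with $\iota^*y=0$, and lift it to $H^*(X,D)$. The class $x\otimes y-1\otimes xy$ in $H^*(X\times X,X\times D)$ restricts to zero on the diagonal. Hence it comes from a class with compact support in the complement of the diagonal and of $X\times D$. Its pull-back by $(\ev_1,\ev_2)$ has compact support in $U$, so its product with $e(E')$ is zero. This gives
\begin{equation*}
\int_X\bigl(\cG_A(x)-\cG_A(1)x\bigr)y=0 .
\end{equation*}
The statement follows, since the annihilator of $\ker\iota^*$ is the image of $\iota_*$.
\end{proof}

\subsection{The differential identity}

We identify $\mathsf{K}$ with the polynomials of degree less than $n$ in a variable $h$, by $D^{j+1}\leftrightarrow h^j$. By Proposition~\ref{prop:G}, for $x\in R$ we can write, with respect to \eqref{eq:split},
\begin{equation*}
\cG(x)=\tau x+\psi(x),\qquad \tau=\sum q^A\tau_A,\quad\psi=\sum q^A\psi_A,
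\end{equation*}
where $\tau_A\in R$ and $\psi_A\in\mathrm{Hom}(R,\QQ[h])$. These series have three properties, which follow from \eqref{eq:positive}, \eqref{eq:degG} and statement \ref{it:unit} of Proposition~\ref{prop:G}.
\begin{enumerate}[(P1)]
\item Only classes $A$ of positive degree occur.
\item $|\tau_A|=1-\kappa(A)$, and $\psi_A(x)$ is a multiple of $h^{|x|-\kappa(A)}$. In particular, $\kappa(A)\leq1$ if $\tau_A\neq0$, and $\kappa(A)\leq n-1$ if $\psi_A\neq0$.
\item $\psi$ has degree at most $n-2$ in $h$.
\end{enumerate}

We regard $\mathrm{Hom}(R,\QQ[h])$ as a module over $R[h]$, where $r\in R$ acts by $(r\phi)(x)=\phi(rx)$. Given $\alpha\in H^2(W;\QQ)$, define an element $\mu$ of this module by
\begin{equation*}
\mu(x)=k^{1-n}\int_X\alpha x .
\end{equation*}
It is supported on the classes with $|x|=n-1$. By Poincar\'e duality and $\alpha D=0$, we have $\mu=0$ only if $\alpha=0$.

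\begin{theorem}\label{th:identity}
Let $W$ be a filling without rational curves. For every $\alpha\in H^2(W;\QQ)$,
\begin{equation}\label{eq:star}
(h-\theta\tau)\bigl(h^{n-1}\mu+\partial_\alpha\psi\bigr)+(\alpha+\partial_\alpha\tau)(\varepsilon+\theta\psi)=\bigl(h^n-k^nq^\ell\bigr)\mu .
\end{equation}
\end{theorem}

\begin{proof}
Let $x\in R$. The $\mathsf{K}$-component of the product $\alpha x\in\mathsf{H}$ is $(\int_X\alpha x)\pt=h^{n-1}\mu(x)$, and $Dx=\varepsilon(x)D$. Thus, with respect to \eqref{eq:split},
\begin{align*}
T_\alpha x&=(\alpha+\partial_\alpha\tau)x+\bigl(h^{n-1}\mu+\partial_\alpha\psi\bigr)(x),\\
T_Dx&=(\theta\tau)x+(\varepsilon+\theta\psi)(x).
\end{align*}
On $\mathsf{K}$ we use statement \ref{it:D} of Proposition~\ref{prop:G}. Since $\alpha D=0$ and $\langle\alpha,\ell\rangle=0$, the operator $T_\alpha$ vanishes there. Also $T_Dh^j=h^{j+1}$ for $j<n-1$, and $T_Dh^{n-1}=k^nq^\ell$. Using (P3), the $\mathsf{K}$-component of $T_DT_\alpha=T_\alpha T_D$ is
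\begin{equation*}
(\alpha+\partial_\alpha\tau)(\varepsilon+\theta\psi)+k^nq^\ell\mu+h\,\partial_\alpha\psi=(\theta\tau)\bigl(h^{n-1}\mu+\partial_\alpha\psi\bigr).
\end{equation*}
Adding $h^n\mu$ to both sides and rearranging, we get \eqref{eq:star}.
\end{proof}

\section{Fillings without rational curves}

In this section we study the solutions of \eqref{eq:star} and we prove the main results. Unless otherwise stated, $W$ is a filling without rational curves.

\subsection{Classes of minimal degree}

If $\kappa(A)=1$, then $\tau_A$ is a rational number by (P2).

\begin{lemma}\label{lem:minimal}
Let $A$ be a class with $\kappa(A)=1$ and $\tau_A\neq0$. Suppose that its degree $d$ is less than $k$ and is the smallest positive degree of an integral class. Let $\alpha\in H^2(W;\QQ)$ be non-zero. Then $\langle\alpha,A\rangle\neq0$, so $H^2(W;\QQ)=\QQ\alpha$. Moreover, if $\langle\alpha,A\rangle=d$, then
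\begin{equation}\label{eq:eps}
\varepsilon=(-\alpha)^{n-1}\mu,\qquad\text{that is,}\qquad\int_X\alpha^n=(-k)^{n-1}.
\end{equation}
\end{lemma}

\begin{proof}
Set $a=\langle\alpha,A\rangle$. The class $A$ is different from $\ell$, and it is not a sum of two classes of positive degree. By (P1), the coefficient of $q^A$ in \eqref{eq:star} gives
\begin{equation*}
(ah+d\alpha)\psi_A=\tau_A\bigl(dh^{n-1}\mu-a\varepsilon\bigr).
\end{equation*}
If $a=0$, evaluating on the classes with $|x|=n-1$ gives $\mu=0$, a contradiction. If $a=d$, the substitution $h=-\alpha$ gives \eqref{eq:eps}.
\end{proof}

\subsection{Fillings with torsion first Chern class}

\begin{theorem}\label{th:CY}
Let $n\geq3$ and $k\geq2$. If $W$ is a filling of $\mathbb{S}^{2n-1}/\Ck$ without rational curves, then $c_1(W)$ is not torsion.
\end{theorem}

\begin{proof}
Suppose that $c=0$. By Corollary~\ref{cor:alpha} there is a class $\alpha$ with $\int_X\alpha^n\neq0$.

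Since $\kappa=\frac nkD$, all the classes which occur in $\tau$ and $\psi$ have $\kappa\geq1$. By (P2), we have $\psi(1)=0$ and $\tau\in\Lambda$, and every class in $\tau$ has $\kappa=1$ and degree $d=k/n$.

Substitute $h=\theta\tau$ in \eqref{eq:star}, and let $B$ be the resulting value of $\varepsilon+\theta\psi$. Then $B(1)=1$ and
\begin{equation*}
(\alpha+\partial_\alpha\tau)B=\bigl((\theta\tau)^n-k^nq^\ell\bigr)\mu .
\end{equation*}
Multiply by $\sum_{j=0}^{n-1}(-\alpha)^j(\partial_\alpha\tau)^{n-1-j}$ and evaluate at $1$. Since $\alpha^n=0$ in $R$, we get
\begin{equation}\label{eq:fermat}
(\partial_\alpha\tau)^n=\bigl((\theta\tau)^n-k^nq^\ell\bigr)(-k)^{1-n}\int_X\alpha^n .
\end{equation}

As $\int_X\alpha^n\neq0$, it follows that $\tau\neq0$. Let $A_1$ be a class which occurs in $\tau$. Its degree $d$ is minimal because $\kappa$ is integral, so Lemma~\ref{lem:minimal} applies. Rescale $\alpha$ so that $\langle\alpha,A_1\rangle=d$; then $\int_X\alpha^n=(-k)^{n-1}$. Applying the lemma to any class $A$ which occurs in $\tau$, we find $\langle\alpha,A\rangle^n=d^n$. Since $D$ and $\alpha$ span $H^2(X;\QQ)$, there is at most one more such class $A_2$, and $\langle\alpha,A_2\rangle=-d$.

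Thus, $\theta\tau=M_1+M_2$ and $\partial_\alpha\tau=M_1-M_2$, where $M_i=d\,\tau_{A_i}q^{A_i}$ and $M_2=0$ if there is no second class. Equation \eqref{eq:fermat} becomes
\begin{equation*}
(M_1+M_2)^n-(M_1-M_2)^n=k^nq^\ell .
\end{equation*}
If $M_2=0$, the left side vanishes. Otherwise, since $n\geq3$, it contains the two different monomials $M_1^{n-1}M_2$ and $M_1^{n-3}M_2^3$. In both cases we have a contradiction.
\end{proof}

\begin{example}
For $n=2$ equation \eqref{eq:fermat} does have solutions. The filling $T^*\mathbb{S}^2$ of $\mathbb{RP}^3$ is compactified by $X=\CP^1\times\CP^1$, with $D$ the diagonal.If $q_1$ and $q_2$ correspond to the two rulings, then $\tau=-(q_1+q_2)$, and \eqref{eq:fermat} reads $(q_1-q_2)^2=(q_1+q_2)^2-4q_1q_2$.
\end{example}

\subsection{Fillings with arbitrary first Chern class}

\begin{lemma}\label{lem:weight}
If $\langle c,A\rangle<0$ for all the classes $A$ which occur in $\tau$, then $c=0$.
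\end{lemma}

\begin{proof}
Take $\alpha=c$ in \eqref{eq:star}, and call $\langle c,A\rangle$ the weight of $q^A$. By \eqref{eq:kappa}, (P1) and (P2), the weights which occur in $\psi$ lie in $\frac1k\ZZ$ and are bounded above. Let $\psi^{(m)}$ be the part of weight $m$.

Suppose that the largest weight $m$ in $\psi$ is positive. The part of weight $m$ of \eqref{eq:star} is
\begin{equation*}
mh\,\psi^{(m)}(x)+\theta\psi^{(m)}(\alpha x)=0 .
\end{equation*}
By descending induction on $|x|$ we get $\psi^{(m)}=0$, a contradiction. So $\psi$ has no positive weights, and the part of weight zero of \eqref{eq:star} is
\begin{equation*}
\theta\psi^{(0)}(\alpha x)=-k^nq^\ell\mu(x).
\end{equation*}
Taking $|x|=n-1$ gives $\mu=0$. Hence $c=0$.
\end{proof}

\begin{proposition}\label{prop:range}
If $2\leq k\leq2n-3$, then $L$ has no filling without rational curves.
\end{proposition}

\begin{proof}
Suppose that $W$ is such a filling. By Theorem~\ref{th:CY}, $c\neq0$. By Lemma~\ref{lem:weight}, some class $f$ which occurs in $\tau$ has $\langle c,f\rangle\geq0$. If $d$ is its degree, then \eqref{eq:kappa} and (P2) give
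\begin{equation*}
0<\frac{nd}{k}\leq\kappa(f)\leq1 .
\end{equation*}
Thus $\kappa(f)=1$, and $d=1$ because $k<2n$. By Lemma~\ref{lem:minimal}, $\langle c,f\rangle\neq0$, so $s=k-n$ is positive. By the same lemma, $H^2(W;\QQ)=\QQ\alpha$, where $\langle\alpha,f\rangle=1$ and $\alpha$ satisfies \eqref{eq:eps}.

The classes $f$ and $e=\ell-kf$ form a basis of $H_2(X;\QQ)$. For an integral class $A=df+be$ we have
\begin{equation*}
\langle D,A\rangle=d,\qquad\langle\alpha,A\rangle=d-kb,\qquad\kappa(A)=d-sb ,
\end{equation*}
and in particular $b\in\frac1s\ZZ$. Set $Q=\tau_fq^f$ and $P=q^e$. Then
\begin{equation*}
\theta=Q\frac{\partial}{\partial Q},\qquad\partial_\alpha=\theta-kP\frac{\partial}{\partial P},\qquad k^nq^\ell=\gamma\,Q^kP,
\end{equation*}
with $\gamma$ a non-zero rational number.

Write $\tau=\sum\tau^{[b]}P^b$ and $\psi=\sum\psi^{[b]}P^b$. By (P1) and (P2), the coefficients are polynomials in $Q$ without constant term, and the exponents $b$ are bounded below. Moreover, $\tau$ has no negative exponents and $\tau^{[0]}=Q$.

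We shall solve \eqref{eq:star} order by order in $P$. Set
\begin{equation*}
w=h+\alpha,\qquad S=\sum_{j=0}^{n-2}h^{n-2-j}(-\alpha)^j,\qquad\cD_b=w\theta+kb\,(Q-h).
\end{equation*}
Then
\begin{equation}\label{eq:S}
wS=h^{n-1}-(-\alpha)^{n-1},\qquad w\bigl(hS+(-\alpha)^{n-1}\bigr)=h^n .
\end{equation}
Multiplication by $w$ is injective on $\mathrm{Hom}(R,\QQ[h])$. If $b\neq0$, looking at the highest power of $Q$ shows that $\cD_b$ is injective on polynomials in $Q$ with coefficients in this module, and also after reduction modulo $h^n$.

\emph{Negative orders.} If the smallest exponent $b$ in $\psi$ were negative, the coefficient of $P^b$ in \eqref{eq:star} would give $\cD_b\psi^{[b]}=0$. So there are no negative exponents.

\emph{Order zero.} Using \eqref{eq:eps} and $\alpha^n=0$, the coefficient of $P^0$ gives
\begin{equation*}
w\theta\psi^{[0]}=Q\bigl(h^{n-1}-(-\alpha)^{n-1}\bigr)\mu .
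\end{equation*}
Hence $\psi^{[0]}=QS\mu$.

\emph{Orders $0<b\leq1$.} Suppose that $\psi^{[b']}=0$ for $0<b'<b$, and write $\eta=\tau^{[b]}$. The coefficient of $P^b$ in \eqref{eq:star} is
\begin{equation*}
\cD_b\psi^{[b]}-(\theta\eta)\,wS\mu-kb\,\eta\bigl((-\alpha)^{n-1}+QS\bigr)\mu=-\delta_{b,1}\,\gamma\,Q^k\mu .
\end{equation*}
Set $\xi=\psi^{[b]}-\eta S\mu$. It is a polynomial in $Q$ without constant term, and it has degree at most $n-2$ in $h$ by (P3). The last equation becomes
\begin{equation*}
\cD_b\xi=kb\,\eta\bigl(hS+(-\alpha)^{n-1}\bigr)\mu-\delta_{b,1}\,\gamma\,Q^k\mu .
\end{equation*}
Multiplying by $w$ and using \eqref{eq:S}, we get
\begin{equation}\label{eq:key}
\cD_b(w\xi)=kb\,h^n\eta\mu-\delta_{b,1}\,\gamma\,Q^kw\mu .
\end{equation}

If $b<1$, then \eqref{eq:key} gives $w\xi\equiv0$ modulo $h^n$. Since $w\xi$ has degree less than $n$ in $h$, we have $\xi=0$. Then $\eta\mu=0$ by \eqref{eq:key}, and so $\psi^{[b]}=0$. By induction, \eqref{eq:key} holds for $b=1$.

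For $b=1$ write $w\xi=\sum\xi_dQ^d$, where $\xi_0=0$. Modulo $h^n$, equation \eqref{eq:key} says that
\begin{equation*}
k\,\xi_{d-1}=\bigl((k-d)h-d\alpha\bigr)\xi_d-\delta_{d,k}\,\gamma\,w\mu\qquad(d\geq1).
\end{equation*}
Solving from the top, we find $\xi_d=0$ for $d\geq k$, then $k\xi_{k-1}=-\gamma w\mu$, and finally
\begin{equation*}
0=k^k\xi_0\equiv-\gamma\,F(h,\alpha)\mu\mod h^n,\qquad F(h,y)=(h+y)\prod_{d=1}^{k-1}\bigl((k-d)h-dy\bigr).
\end{equation*}

By \eqref{eq:eps}, the elements $h^i\alpha^j\mu$ with $0\leq i,j\leq n-1$ are linearly independent modulo $h^n$. The polynomial $F$ is homogeneous of degree $k$, and $k-(n-2)\leq n-1$ by hypothesis. Therefore, the coefficients of $h^{n-2}$ and $h^{n-1}$ in $F(h,1)$ both vanish. That is, the derivative of order $n-2$ of $F(h,1)$ has a multiple root at $0$.

On the other hand, $F(h,1)$ has the $k$ different real roots $-1$ and $d/(k-d)$, with $1\leq d\leq k-1$. By Rolle's theorem, all its non-constant derivatives have only simple roots. This contradiction proves the proposition.
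\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{th:main}
Let $n\geq3$ and $k\geq2$. The lens space $\mathbb{S}^{2n-1}/\Ck$, with its standard contact structure, has a strong symplectic filling without rational curves if and only if $k\geq2n-2$.
\end{theorem}

\begin{proof}
The condition is necessary by Proposition~\ref{prop:range}.

Let $k\geq2n-2$. Let $W$ be a disc bundle in the resolution $\cO(-k)$, with a symplectic form which is standard near the boundary. Choose $J$ generic in the interior of $W$ and standard elsewhere. By the maximum principle, a non-constant sphere lies in $W$ and meets its interior. It covers a simple sphere, which is regular. The class of this simple sphere is $j$ times that of a line in the zero section, with $j\geq1$ because its area is positive. It belongs to a manifold of real dimension
\begin{equation*}
2\bigl(n-3+j(n-k)\bigr)\leq2(2n-3-k)<0 .
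\end{equation*}
Hence, there is no such sphere.
\end{proof}

\section{Applications}

In this section we give two consequences of the previous theorems and we compare them with earlier results.

\subsection{Links of singularities}

\begin{corollary}\label{cor:liouville}
Let $n\geq3$ and let $L$ be the link of $\CC^n/\Ck$.
\begin{enumerate}[1.]
\item If $2\leq k\leq2n-3$, then $L$ has no symplectically aspherical filling. In particular, it has no Liouville filling.
\item If $k\geq2$, then $L$ has no symplectically aspherical filling with torsion first Chern class.
\end{enumerate}
\end{corollary}

\begin{proof}
A symplectically aspherical filling is without rational curves, so Theorems~\ref{th:main} and~\ref{th:CY} apply.
\end{proof}

\begin{example}
Since $n\leq2n-3$ for every $n\geq3$, the link of the Calabi-Yau cone $\CC^n/\mathsf{C}_n$ is never Liouville fillable. This singularity is not terminal, and it has a crepant resolution. The first non-canonical case is $\mathbb{S}^7/\mathsf{C}_5$.
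\end{example}

\begin{remark}
For $k=2$, Corollary~\ref{cor:liouville} contains Zhou's theorem on real projective spaces \cite{Z2}, and for $k<n$ it overlaps with other results of \cite{Z1,Z2}. The singularities with $k\geq n$ lie outside the terminal case treated there. For $k\geq2n-2$, Theorem~\ref{th:main} shows that Liouville fillings cannot be excluded by proving that every filling contains rational curves.
\end{remark}

\subsection{Projective spaces as symplectic hypersurfaces}

A classical result in algebraic geometry says that, for $n\geq3$, an ample divisor $\CP^{n-1}$ in a projective manifold has normal bundle $\cO(1)$ (see \cite{Bad}). We obtain the following symplectic counterpart.

\begin{corollary}
Let $(X,\omega)$ be a closed connected symplectic manifold of dimension $2n\geq6$. Let $D\subset X$ be a symplectic submanifold which is symplectomorphic to $\CP^{n-1}$ with a multiple of the Fubini-Study form, and which is Poincar\'e dual to a positive multiple of $[\omega]$. Then the normal bundle of $D$ is $\cO(k)$, with $k=1$ or $k\geq2n-2$.
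\end{corollary}

\begin{proof}
The degree $k$ of the normal bundle is positive, since it is a positive multiple of the area of a line. By the symplectic neighbourhood theorem, the complement of a small disc bundle around $D$ is a strong filling of $\mathbb{S}^{2n-1}/\Ck$. The form $\omega$ is exact on this filling, so Corollary~\ref{cor:liouville} applies.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACR} J.~A. Arciniega-Nev\'arez, J.~L. Cisneros-Molina and A.~Romano-Vel\'azquez, \emph{Cheeger-Chern-Simons classes of representations of finite subgroups of $\mathrm{SL}(2,\CC)$ and the spectrum of rational double point singularities}, arXiv preprint, 2023.

\bibitem{Bad} L.~B\u{a}descu, \emph{On ample divisors}, Nagoya Math. J. \textbf{86} (1982).

\bibitem{CS} J.~Cheeger and J.~Simons, \emph{Differential characters and geometric invariants}, in: Geometry and Topology, Lecture Notes in Math. 1167, Springer, 1985.

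\bibitem{CM} K.~Cieliebak and K.~Mohnke, \emph{Symplectic hypersurfaces and transversality in Gromov-Witten theory}, J. Symplectic Geom. \textbf{5} (2007).

\bibitem{CG} T.~Coates and A.~Givental, \emph{Quantum Riemann-Roch, Lefschetz and Serre}, Ann. of Math. \textbf{165} (2007).

\bibitem{EKP} Y.~Eliashberg, S.~S. Kim and L.~Polterovich, \emph{Geometry of contact transformations and domains: orderability versus squeezing}, Geom. Topol. \textbf{10} (2006).

\bibitem{FO} K.~Fukaya and K.~Ono, \emph{Arnold conjecture and Gromov-Witten invariant}, Topology \textbf{38} (1999).

\bibitem{GN} P.~Ghiggini and K.~Niederkr\"uger, \emph{On the symplectic fillings of standard real projective spaces}, J. Fixed Point Theory Appl. \textbf{24} (2022).

\bibitem{Giv} A.~Givental, \emph{Equivariant Gromov-Witten invariants}, Internat. Math. Res. Notices (1996).

\bibitem{Hir} A.~Hirschi, \emph{Properties of Gromov-Witten invariants defined via global Kuranishi charts}, arXiv preprint, 2023.

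\bibitem{HS} A.~Hirschi and M.~Swaminathan, \emph{Global Kuranishi charts and a product formula in symplectic Gromov-Witten theory}, Selecta Math. \textbf{30} (2024).

\bibitem{IMM} H.~Iritani, E.~Mann and T.~Mignon, \emph{Quantum Serre theorem as a duality between quantum $D$-modules}, Int. Math. Res. Not. (2016).

\bibitem{KKP} B.~Kim, A.~Kresch and T.~Pantev, \emph{Functoriality in intersection theory and a conjecture of Cox, Katz, and Lee}, J. Pure Appl. Algebra \textbf{179} (2003).

\bibitem{LT} J.~Li and G.~Tian, \emph{Virtual moduli cycles and Gromov-Witten invariants of general symplectic manifolds}, in: Topics in Symplectic $4$-Manifolds, International Press, 1998.

\bibitem{McD} D.~McDuff, \emph{Symplectic manifolds with contact type boundaries}, Invent. Math. \textbf{103} (1991).

\bibitem{MS} D.~McDuff and D.~Salamon, \emph{$J$-holomorphic curves and symplectic topology}, 2nd ed., Amer. Math. Soc., 2012.

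\bibitem{Pan} R.~Pandharipande, \emph{Rational curves on hypersurfaces (after A.~Givental)}, Ast\'erisque \textbf{252} (1998).

\bibitem{Sch} M.~Schlessinger, \emph{Rigidity of quotient singularities}, Invent. Math. \textbf{14} (1971).

\bibitem{Z1} Z.~Zhou, \emph{$(\mathbb{RP}^{2n-1},\xi_{\mathrm{std}})$ is not exactly fillable for $n\neq2^k$}, Geom. Topol. \textbf{25} (2021).

\bibitem{Z2} Z.~Zhou, \emph{On fillings of contact links of quotient singularities}, arXiv:2208.06086.

\end{thebibliography}

\end{document}
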